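\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\tO}{\widetilde O}
\newcommand{\cI}{\mathcal I}
\newcommand{\med}{\operatorname{med}}
\newcommand{\score}{\operatorname{sc}}
\newcommand{\SW}{\mathrm{SW}}\newcommand{\NW}{\mathrm{NW}}
\newcommand{\SE}{\mathrm{SE}}\newcommand{\NE}{\mathrm{NE}}
\newcommand{\Shift}{\textsf{shift}}
\newcommand{\Toggle}{\textsf{toggle}}
\newcommand{\Eval}{\textsf{eval}}

\title{\bf Exact Dynamic LIS:\\ Going below $\sqrt n$ Time per Update}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A \emph{longest increasing subsequence} (LIS) of a sequence of $n$ numbers is a longest chain in a two-dimensional partial order. We study how to maintain its exact length while elements are inserted and deleted at arbitrary positions. The known update times are $\tO(k)$, where $k$ is the length of the LIS [Chen et al.\ 2013], and $\tO(n^{2/3})$ [Kociumaka and Seddighin STOC'21]. For weighted elements, time $O(n^{1/2-\varepsilon})$ would imply a truly subcubic algorithm for all-pairs shortest paths [Gawrychowski and Janczewski 2021]. It has remained open whether the unweighted problem can be solved that fast.

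We show that it can: we give a Monte Carlo algorithm with amortized update time $\tO(n^{4/9})$. Loosely inspired by the chain/antichain strategy of Grandoni et al.\ [SODA'21], we divide the order into one part made of few antichains and another part whose pieces contain few disjoint long chains. For the first part we show that the distance matrix across $q$ antichains can be updated in time $\tO(q)$, whatever their size. In the second part a small sample of points meets an optimal chain. The two parts are joined by splitting each update into two halves, each of which changes the distances along a cut only on a prefix.
\end{abstract}

\section{Introduction}

Let $a_1,\dots,a_n$ be a sequence of numbers. An \emph{increasing subsequence} is given by indices $i_1<\dots<i_k$ with $a_{i_1}<\dots<a_{i_k}$, and an LIS is one with the largest $k$. An LIS can be found in time $O(n\log n)$. In the \emph{dynamic LIS problem} the sequence undergoes insertions and deletions, and the length of an LIS must be reported after each of them. This is one of the simplest dynamic programs whose table can change almost everywhere after a single update.

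Chen, Chu and Pinsker~\cite{CCP} solved the problem in time $\tO(k)$ per update, which is nearly linear in the worst case. Mitzenmacher and Seddighin~\cite{MS} obtained a constant-factor approximation in time $\tO(n^\varepsilon)$, and Gawrychowski and Janczewski~\cite{GJ1} a $(1+\varepsilon)$-approximation in polylogarithmic time. The first exact algorithm with sublinear update time is due to Kociumaka and Seddighin~\cite{KS}. It is Monte Carlo and takes time $\tO(n^{2/3})$. To our knowledge this is still the best exact bound in the literature.

There is reason to expect an obstacle at $\sqrt n$. An update and query time of $O(n^{1/2-\varepsilon})$ would give a truly subcubic algorithm for all-pairs shortest paths if it were achieved for weighted LIS~\cite{GJ2}, or for distances in weighted planar graphs~\cite{AD}. This leaves two questions for unweighted LIS: can $n^{2/3}$ be improved, and can one go polynomially below $\sqrt n$?

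\paragraph{Our result.} We answer both questions with an algorithm whose amortized update time is $\tO(n^{4/9})$ (Theorem~\ref{thm:main}). Its answers are correct with high probability, even if the updates depend on earlier answers.

Our approach is loosely inspired by the All-Pairs LCA algorithm of Grandoni, Italiano, {\L}ukasiewicz, Parotsidis and Uzna\'nski~\cite{GILPU}. They cover a DAG by $\ell$ chains and $O(n/\ell)$ antichains, treat the two families with different tools, and combine the answers along a topological order that keeps each antichain together. We too use different tools for two parts of the order, though not their decomposition algorithm. We peel the order into antichains, called \emph{layers}, and group every $Q$ consecutive layers into a \emph{piece}. A piece is \emph{fat} if it has more than $wQ$ points and \emph{thin} otherwise. The fat pieces consist of at most $n/w$ antichains in total. A thin piece contains at most $2w$ disjoint chains with $Q/2$ points each.

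For the fat pieces we prove that the boundary-to-boundary distances across $q$ layers can be updated in time $\tO(q)$, and that a change arriving from earlier layers passes through them in time $\tO(1)$. So the fat pieces cost $\tO(q+n/(wq))$ per update. For the next $Q/4$ updates, optimal chains keep at least $Q/2$ points in every piece, so $\tO(w)$ sampled \emph{hubs} suffice in a thin piece. The distances to and from a hub are maintained by the antichain method in time $\tO(\sqrt Q+w)$. With periodic rebuilding, the dominant terms of the update time are
\[
\tO\Bigl(q+\frac{n}{wq}+w\sqrt Q+\frac{nw}{Q}\Bigr).
\]
The choice $w=n^{1/9}$, $q=n^{4/9}$, $Q=n^{2/3}$ gives the result.

\paragraph{Related work.} The closest work is~\cite{KS}. Grouping consecutive layers, treating light and heavy groups differently, sampling points to catch an optimal chain, and periodic rebuilding all appear there. Hitting long paths by sampling goes back to Ullman and Yannakakis~\cite{UY}. We use Tiskin's multiplication of unit-Monge matrices~\cite{Tis} for preprocessing. Trees of such products were used for dynamic string alignment by Charalampopoulos, Kociumaka and Mozes~\cite{CKM}, and Gorbachev and Kociumaka~\cite{GK} exploit Monge matrices with few nonzero mixed differences. Our envelope tree adapts that of Overmars and van Leeuwen~\cite{OvL}. The fact that a local perturbation spreads along monotone curves is familiar from second-class particles in Hammersley's process~\cite{CG}. Our contributions are the update time proportional to the height of a band, and the way such bands are combined with hubs.

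For recent progress on static range LIS queries see~\cite{Kor,GD}. The square-root barrier for dynamic planar reachability is addressed in~\cite{KW}.

\section{Preliminaries}\label{sec:prelim}

\begin{problem}[Dynamic LIS]
Maintain a sequence under insertions and deletions at arbitrary positions, and report the length of an LIS after every update.
\end{problem}

We restart whenever the length doubles or halves, so we may assume that it is $\Theta(n)$. The notation $\tO$ hides factors polylogarithmic in $n$. We write $[\,\cdot\,]$ for the indicator of a condition.

\paragraph{The grid.} Give each element two labels in $\{1,\dots,N\}$, where $N=n^{O(1)}$ is a power of two. The label $x$ respects positions. The label $y$ respects values, and among equal values the later element gets the smaller label. Such labels can be maintained with $O(\log n)$ amortized label changes per update~\cite{BCDFZ}. We perform them by deleting the affected elements and inserting them again. It thus suffices to maintain the size of a longest chain in a set of \emph{points} of $\{1,\dots,N\}^2$, with at most one point per row and per column.

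Let $\cI=\{-N,\dots,N\}$. A \emph{vertex} is a pair $(x,y)\in\mathbb Z^2$ whose \emph{diagonal} $x-y$ lies in $\cI$. Vertices are compared coordinatewise. A \emph{path} takes steps $(1,0)$, $(0,1)$ and $(1,1)$. The \emph{cell} $p=(x_p,y_p)$ is the unit square with corners $p^-=p-(1,1)$ and $p$. A path \emph{collects} a point $p$ if it takes the step from $p^-$ to $p$. We want the largest number of points collected on a path from $\bot=(0,0)$ to $\top=(N,N)$.

\paragraph{Cuts and bands.} A \emph{cut} $\gamma$ chooses a vertex $\gamma(t)$ on every diagonal $t\in\cI$, such that $\gamma(t+1)-\gamma(t)\in\{(1,0),(0,-1)\}$. Cuts are compared pointwise. Pointwise minima and maxima of cuts are cuts, and for $\alpha\le\beta$ we put $\med(\alpha,\gamma,\beta)=\max(\alpha,\min(\gamma,\beta))$. The vertical line $v_m(t)=(m,m-t)$ is a cut. So is $\partial_s$, which takes on each diagonal the lowest vertex that is at least $s$. Every cut that we use can be evaluated in time $\tO(1)$.

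A cell $p$ on diagonal $t$ is \emph{above} $\gamma$ if $\gamma(t)\le p^-$, and \emph{below} $\gamma$ otherwise. For $\alpha\le\beta$, the \emph{band} $(\alpha,\beta)$ contains the cells above $\alpha$ and below $\beta$. We need two facts.
\begin{enumerate}
\item[(F1)] If $\alpha\le\mu\le\beta$, a path from $\alpha$ to $\beta$ stays between $\alpha$ and $\beta$ and has a vertex on $\mu$. Indeed, the signed number of diagonal steps from a cut to the current vertex grows by $0$ or $1$ in each step.
\item[(F2)] If $t_1\le t_2$ and $t_1'\ge t_2'$, then paths from $\alpha(t_1)$ to $\beta(t_1')$ and from $\alpha(t_2)$ to $\beta(t_2')$ share a vertex, by planarity.
\end{enumerate}

\paragraph{Half points.} A cell $p$ divides the vertices into four quadrants:
\begin{align*}
\NW&=\{x<x_p,\ y\ge y_p\},&\NE&=\{x\ge x_p,\ y\ge y_p\},\\
\SW&=\{x<x_p,\ y<y_p\},&\SE&=\{x\ge x_p,\ y<y_p\}.
\end{align*}
A cut avoids $\NE$ if $p$ is above it, and avoids $\SW$ if $p$ is below it. No path meets both $\NW$ and $\SE$.

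\begin{definition}
A \emph{half point} at $p$ gives a bonus of $1$ to every path that meets $\NW$ or takes the step from $p^-$ to $p$. The \emph{score} $\score(\pi)$ of a path is the number of points it collects, plus this bonus if there is a half point. We write $D(\sigma,\sigma')$ for the maximum score of a path from $\sigma$ to $\sigma'$, or $-\infty$ if $\sigma\not\le\sigma'$.
\end{definition}

An insertion takes a cell from empty to half point and then to point. A deletion does the reverse. Each of these transitions is a \emph{half-update}, and there is never more than one half point. Extending a path never lowers its score. If $\pi_1$ ends and $\pi_2$ starts at $u$, then checking the four quadrants gives
\begin{equation}\label{eq:concat}
\score(\pi_1\pi_2)=\score(\pi_1)+\score(\pi_2)-[\text{there is a half point and }u\in\NW].
\end{equation}

The \emph{band matrix} of $(\alpha,\beta)$ is $M_{\alpha\beta}[t,t']=D(\alpha(t),\beta(t'))$, where \emph{the half point is ignored unless the band contains it}. The finite entries of column $t'$ form an interval $lo(t')\le t\le hi(t')$, and both $lo$ and $hi$ are nondecreasing. The same holds for the transpose.

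\begin{lemma}\label{lem:monge}
Let $\alpha\le\mu\le\beta$ and $M=M_{\alpha\beta}$.
\begin{enumerate}
\item[(a)] $M[t,t']=\max_z\bigl(M_{\alpha\mu}[t,z]+M_{\mu\beta}[z,t']\bigr)$. The maximum is attained at every $z$ such that $\mu(z)$ lies on an optimal path.
\item[(b)] (Monge property.) If $t_1<t_2$ and $t_1'<t_2'$, then $M[t_1,t_1']+M[t_2,t_2']\ge M[t_1,t_2']+M[t_2,t_1']$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), split a path at a vertex $u$ of $\mu$, using (F1). If the half point is below $\mu$, then $u\notin\SW$. The second part then earns a bonus only if $u\in\NW$, in which case the first part earns it too. So the first part alone determines the bonus. The case of a half point above $\mu$ is symmetric. For (b), if the right-hand side is finite, its two optimal paths share a vertex by (F2). Exchanging their tails preserves the total score by~\eqref{eq:concat}.
\end{proof}

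The \emph{mixed differences} $M[t,t']+M[t+1,t'+1]-M[t,t'+1]-M[t+1,t']$ are therefore nonnegative integers wherever the four entries are finite. Their sum over a rectangle telescopes to the four corners. Hence:
\begin{enumerate}
\item[(F3)] On a rectangle of entries from $\{0,\dots,H\}$, the mixed differences sum to at most $2H$.
\end{enumerate}

For a cell $p$ of the band, the \emph{block} of $p$ is the rectangle of pairs $(t,t')$ with $\alpha(t)\in\SW$ and $\beta(t')\in\NE$. All its entries are finite. The next lemma is the reason for introducing half points.

\begin{lemma}\label{lem:monotone}
Consider a half-update at a cell $p$ of $(\alpha,\beta)$. Let $\epsilon=1$ if it creates the half point and $\epsilon=-1$ if it removes it. There is a nonincreasing function $\theta$ such that every finite entry $M_{\alpha\beta}[t,t']$ changes by $\epsilon\,[t'<\theta(t)]$. Outside the block, a finite entry changes if and only if $\alpha(t)$ or $\beta(t')$ lies in $\NW$.
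\end{lemma}
\begin{proof}
Let $\score_0$ be the score in the state without the half point; it is additive. In the state with the half point the score is $\score_0+\chi$. Here $\chi$ is the bonus if $p$ is empty in the former state, and $\chi=[\text{the path meets }\NW]$ if $p$ is a point. An entry changes exactly when some $\score_0$-optimal path has $\chi=1$.

A path with an endpoint in $\NW$ has $\chi=1$, and one with an endpoint in $\SE$ has $\chi=0$. Along either cut the vertices of $\NW$ come first and those of $\SE$ come last. It remains to prove monotonicity inside the block.

Let $t_1\le t_2$ and $t_1'\le t_2'$ be in the block, and let $\pi_i$ be $\score_0$-optimal for $(t_i,t_i')$. Suppose that $\chi(\pi_2)=1$ and $\chi(\pi_1)=0$. The last vertex of $\pi_2$ in $\SW$ is on the top side of $\SW$, and that of $\pi_1$ is on its right side. By (F2), applied between $\alpha$ and the boundary of $\SW$, the paths share a vertex in $\SW$. Symmetrically, they share a vertex in $\NE$. Replacing the part of $\pi_1$ between these vertices by that of $\pi_2$ gives a $\score_0$-optimal path for $(t_1,t_1')$ with $\chi=1$.
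\end{proof}

\paragraph{Layers.} Fix a source $s\in\{0,\dots,N\}^2$ and a set of points above $\partial_s$, with no half point. Let $k=D(s,\top)$. \emph{Layer} $j$ consists of the points $p$ with $D(s,p)=j$. The layers are antichains, and they can be computed in near-linear time by patience sorting. Put $\lambda_0=\partial_s$. For $1\le j\le k$, let the \emph{level cut} $\lambda_j$ be the minimum of $\partial_p$ over the points $p$ of layer $j$. It is evaluated by binary search in that layer.

The vertex $\lambda_j(t)$ is the lowest one on diagonal $t$ with $D(s,\cdot)\ge j$. One diagonal step raises $D(s,\cdot)$ by at most one. Hence $D(s,\cdot)$ equals $j$ on $\lambda_j$, and the band $(\lambda_i,\lambda_j)$ contains exactly the layers $i+1,\dots,j$. On $\partial_\top$ the value is $k$.

\section{Fast Updates in a Band of Small Height}\label{sec:band}

This section proves our main tool. A \emph{step} of a function on $\cI$ is a pair $t,t+1$ on which its values differ.

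\begin{theorem}\label{thm:band}
Let $\partial_\bot\le\alpha\le\beta\le\partial_\top$. Suppose that the band $(\alpha,\beta)$ initially has $r$ points and no half point, and never contains a chain of more than $H\ge1$ points. After $\tO(r+1)$ preprocessing, any entry of $M_{\alpha\beta}$ can be returned in time $\tO(1)$, and a half-update can be performed in time $\tO(H)$. The half-update also returns a function $\theta$ as in Lemma~\ref{lem:monotone} with $O(H)$ steps.
\end{theorem}

Put $\gamma_m=\med(\alpha,v_m,\beta)$, so that $\gamma_0=\alpha$ and $\gamma_{2N}=\beta$. We use a binary tree whose nodes are the dyadic intervals $[a,b]\subseteq[0,2N]$ of length at least one. Node $[a,b]$ represents the band $(\gamma_a,\gamma_b)$, which contains those cells of $(\alpha,\beta)$ that have $a<x\le b$. Nodes that have never contained a point or half point are not stored. The proofs of the following two lemmas are deferred to Section~\ref{sec:missing}.

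\begin{lemma}\label{lem:static}
In time $\tO(r+1)$ one can prepare $\tO(1)$-time access to the entries of the initial band matrices of all nodes.
\end{lemma}

\begin{lemma}[Envelope]\label{lem:envelope}
Let $M$ be a band matrix or its transpose, and let $f$ be an integer function on an interval of its rows. Suppose that $c$ \emph{marks} divide this interval into parts on which $f$ is constant. Suppose also that $\max_{t\in J}M[t,t']$ can be computed in time $\tO(1)$ for every column $t'$ and every interval $J$ inside one part. In time $\tO(c+1)$ one can build a structure that supports:
\begin{enumerate}
\item[(a)] computing $\max_t\bigl(f(t)+M[t,t']\bigr)$ for a given $t'$, in time $\tO(1)$;
\item[(b)] adding a mark, or adding an integer to $f$ on a prefix and marking its end, in time $\tO(1)$;
\item[(c)] following a half-update that changes $M[t,t']$ by $\epsilon[t'<\theta(t)]$, where $\theta$ has $c'$ steps, in time $\tO(c'+1)$.
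\end{enumerate}
While $M$ is unchanged, all earlier versions remain available for (a).
\end{lemma}

The main step is to evaluate the matrix of a node on the block of $p$ without multiplying the matrices of its children.

\begin{lemma}\label{lem:block}
Let $p$ be a cell of an internal node $[a,b]$, and suppose that any half point is at $p$. Given $\tO(1)$-time access to the current matrices of the two children, one can prepare in time $\tO(H)$ an $\tO(1)$-time oracle for the current matrix of the node on the block of $p$.
\end{lemma}
\begin{proof}
Let $m=(a+b)/2$, $A=M_{\gamma_a\gamma_m}$ and $B=M_{\gamma_m\gamma_b}$. Take $(t,t')$ in the block, and write $\sigma=\gamma_a(t)$ and $\sigma'=\gamma_b(t')$.

If $x(\sigma')\le m$, then $p$ is in the left child, $\sigma'$ lies on $\gamma_m$, and the entry is $A[t,t']$. Similarly, if $x(\sigma)\ge m$, the entry is $B[t,t']$. The remaining pairs form a rectangle $R\times C$. For them, every path from $\sigma$ to $\sigma'$ has a vertex on the line $x=m$. This vertex lies between $\alpha$ and $\beta$, and hence on $\gamma_m$. Let $Z$ be the interval of indices $z$ with $x(\gamma_m(z))=m$. Divide it into $Z^+$, where $y(\gamma_m(z))\ge y_p$, and the rest $Z^-$. By Lemma~\ref{lem:monge}(a), the entry is the larger of
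\[
X[t,t']=\max_{z\in Z^+}\bigl(A[t,z]+B[z,t']\bigr)\quad\text{and}\quad
Y[t,t']=\max_{z\in Z^-}\bigl(A[t,z]+B[z,t']\bigr).
\]

Consider $X$, and assume that $Z^+=[z_0,z_1]$ is nonempty. Since $\sigma\in\SW$, all entries of $A$ on $R\times Z^+$ are finite, and they lie in $\{0,\dots,H+1\}$. Put $f_t(z)=A[t,z]-A[t,z_1]$. Each $f_t$ is monotone, because a path can be extended upwards along the line $x=m$. In particular, the first of these functions has at most $H+1$ steps, which we find by binary search.

The function $f_{t+1}$ arises from $f_t$ by subtracting $1$ on one prefix for each unit of mixed difference between rows $t$ and $t+1$. By (F3) there are at most $2(H+1)$ such subtractions in total. The rows where they occur are the steps of the monotone function $t\mapsto f_t(z_0)$. Their ends are the steps of the monotone functions $f_{t+1}-f_t$. So binary search finds all of them in time $\tO(H)$.

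Apply Lemma~\ref{lem:envelope} to $B$ and the first function $f_t$, and perform the subtractions in order, keeping all versions. The hypothesis of the lemma holds because on any subinterval of $Z^+$ the maximum of a column of $B$ is attained at the lowest vertex. Now $X[t,t']$ is $A[t,z_1]$ plus one query to the version for $t$.

For $Y$, all entries of $B$ on $Z^-\times C$ are finite, since $\sigma'\in\NE$. We repeat the argument with the columns of $B$ as the functions and the transpose of $A$ as the matrix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:band}]
A leaf contains at most one point or half point, so its entries are computed directly. An internal node stores its initial matrix, by Lemma~\ref{lem:static}, and the sum of all later changes. The changes are kept in a two-dimensional range tree that supports adding an integer to a rectangle and reading an entry, both in time $\tO(1)$.

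A half-update at $p$ affects the $O(\log N)$ nodes that contain $p$. We process them bottom-up. At each internal one, Lemma~\ref{lem:block} gives the new entries on the block, and the stored data gives the old ones. Outside the block the change is known from Lemma~\ref{lem:monotone}.

We claim that $\theta$ can be taken to have $O(H)$ steps. On the rows of the block, we may take its values between the first column of the block and one past the last. Suppose that $\theta(t+1)<\theta(t)$ for two such rows. At most one of these steps can go from the largest value to the smallest. For every other step, the change of the matrix has a nonzero mixed difference between rows $t$ and $t+1$ inside the block. Then so does the old matrix or the new one. By (F3) this happens for at most $4(H+1)$ rows. The rows outside the block add at most two steps, which proves the claim.

One value of $\theta$ is found by binary search over the columns, and its next step by binary search over the rows. So all of $\theta$ is found in time $\tO(H)$. We record the change as $O(H)$ rectangle additions.
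\end{proof}

\section{Dynamic LIS}\label{sec:main}

We work in \emph{phases} of at most $T$ updates and rebuild everything between phases. A point is \emph{old} if it has been present since the start of the phase, and \emph{new} otherwise. Layers and level cuts always refer to the start of the phase.

Fix a source $s$ on diagonal $t_s$. For a cut $\gamma\ge\partial_s$, let
\[
F_\gamma(t)=M_{\partial_s\gamma}[t_s,t].
\]
When there is no half point, this is $D(s,\gamma(t))$. By Lemma~\ref{lem:monotone}, a half-update below $\gamma$ adds $\epsilon=\pm1$ to $F_\gamma$ on a prefix of $\cI$, which may be empty. A half-update above $\gamma$ leaves $F_\gamma$ unchanged.

\begin{definition}
A \emph{stage} for a band $(\alpha,\beta)$ holds a function $f$ on $\cI$ and offers three operations. The operation $\Shift(\tau,\epsilon)$ adds $\epsilon$ to $f(t)$ for all $t<\tau$. The operation $\Toggle$ performs a half-update in the band. The operation $\Eval(t')$ returns $F_\beta(t')$, provided that $f=F_\alpha$.
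\end{definition}

A \emph{cascade} consists of cuts $\partial_s=\beta_0\le\dots\le\beta_m=\partial_\top$ and a stage for each band $(\beta_{i-1},\beta_i)$. It also stores every function $F_{\beta_i}$ by its steps, with $\tO(1)$-time evaluation and prefix addition. Algorithm~\ref{alg:cascade} performs a half-update. By induction on $i$, stage $i$ holds the correct input when it is evaluated, and the binary search is valid because $F_{\beta_i}$ changes on a prefix. The cost is one $\Toggle$, plus $\tO(1)$ calls to $\Shift$ and $\Eval$ per stage. For $s=\bot$, the length of the LIS is $F_{\partial_\top}(0)$.

\begin{algorithm}[t]
\caption{Half-update with sign $\epsilon$ at a cell $p$}\label{alg:cascade}
\begin{algorithmic}[1]
\STATE Find the band $(\beta_{j-1},\beta_j)$ containing $p$, and call $\Toggle$ on its stage
\FOR{$i=j,\dots,m$}
\STATE By binary search, find the prefix $\{t<\tau\}$ on which $\Eval$ of stage $i$ differs from the stored $F_{\beta_i}$
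\STATE Add $\epsilon$ to the stored $F_{\beta_i}$ on this prefix
\STATE If $i<m$, call $\Shift(\tau,\epsilon)$ on stage $i+1$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\subsection{Handling Few Antichains}\label{sec:antichains}

An \emph{explicit stage} for $(\alpha,\beta)$ consists of the structure of Theorem~\ref{thm:band} and an envelope for $f$ and $M_{\alpha\beta}$. We mark the steps of $f$. We also mark the places where $\alpha$ crosses the row or column of a point or half point of the band.

A finite entry of $M_{\alpha\beta}$ depends only on the position of its endpoints relative to these rows and columns. Between two marks, the finite entries of a column are therefore equal, and Lemma~\ref{lem:envelope} applies. By Lemma~\ref{lem:monge}(a), its query implements $\Eval$. Thus $\Shift$ and $\Eval$ take time $\tO(1)$. If the chains of the band have at most $H$ points, then $\Toggle$ takes time $\tO(H)$.

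\begin{lemma}\label{lem:antichains}
Let $s\in\{0,\dots,N\}^2$, a cut $\gamma^*$ and an integer $q\ge1$ be given, together with $r$ points above $\partial_s$ that form $k$ layers. There is a deterministic structure with preprocessing time $\tO(r+1)$ that supports up to $q^2$ updates above $\partial_s$, in amortized time $\tO(q+k/q+r/q^2)$ per half-update. At any moment it returns $D(s,\gamma^*(t))$ in time $\tO(1)$, for every $t$ with $s\le\gamma^*(t)\le\partial_\top(t)$.
\end{lemma}
\begin{proof}
\emph{Initial cuts.} The cuts $\lambda_0,\lambda_q,\lambda_{2q},\dots$ and $\partial_\top$ divide the points into \emph{groups} of at most $q$ layers. For a group $(\alpha_0,\beta_0)$, call the cuts $\med(\alpha_0,v_m,\beta_0)$ \emph{admissible}. We add at most $r/q^2$ admissible cuts in total, so that every band has at most $q^2$ points. Each band gets an explicit stage.

An admissible cut $\gamma$ follows $\beta_0$, then descends vertically, and then follows $\alpha_0$. So initially $F_\gamma$ is monotone and has at most $q$ steps, and it is constant on $\alpha_0$ and on $\beta_0$. An initial value is found by binary search over the level cuts. The preprocessing thus takes time $\tO(r+1)$. Each half-update adds at most one step to $F_\gamma$. Hence $F_\gamma$ has $O(q^2)$ steps throughout the phase, for every admissible $\gamma$, stored or not.

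\emph{Splitting.} When an update leaves a band $(\alpha,\beta)$ with $2q$ new points, we split it by an admissible cut $\mu=\med(\alpha,v_m,\beta)$ with $q$ new points on each side. We build the stage for $(\alpha,\mu)$ from the current points and $F_\alpha$, in time $\tO(q^2)$.

Next we compute $F_\mu$. Where $x(\mu(t))<m$, the cut $\mu$ agrees with $\beta$, and we copy $F_\beta$. Where $x(\mu(t))>m$, we copy $F_\alpha$. On the line $x=m$ the function $F_\mu$ is monotone, and we find its $O(q^2)$ steps by binary search with $\Eval$. Finally we build the stage for $(\mu,\beta)$. A split costs $\tO(q^2)$, and there is at most one split per $q$ insertions.

Every chain in a band has at most $q$ old and $2q$ new points, so $\Toggle$ takes time $\tO(q)$. The number of stages is $O(k/q+r/q^2+q)$. This gives the stated update time.

\emph{Queries.} For each band $(\alpha,\beta)$ of the cascade we keep a second explicit stage, for $(\alpha,\beta^*)$ with $\beta^*=\med(\alpha,\gamma^*,\beta)$. It receives the same shifts and the half-updates that fall into it, and it is rebuilt at splits. This changes the costs by a constant factor.

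To answer a query $\sigma=\gamma^*(t)$, find by binary search a band with $\alpha(t)\le\sigma\le\beta(t)$. Then $\beta^*(t)=\sigma$, and the second stage returns $F_{\beta^*}(t)$. This equals $D(s,\sigma)$ unless there is a half point above $\beta^*$. In that case $\sigma\notin\NE$, so a path ending at $\sigma$ earns the bonus exactly when $\sigma\in\NW$. We then add $[\sigma\in\NW]$.
\end{proof}

\subsection{Handling Few Long Chains}\label{sec:chains}

Now let $s=\bot$. We build a single stage for many layers, provided that they have few points.

\begin{lemma}\label{lem:chains}
Let $Q\ge4$, and let $(\alpha,\beta)=(\lambda_i,\lambda_{i+Q})$ initially have $r$ points, where $r\le Q^{3/2}$. Suppose that the phase has $T\le Q/4$ updates in all, chosen independently of our random bits. There is a stage for $(\alpha,\beta)$ with preprocessing time $\tO(r^2/Q)$, in which $\Shift$ and $\Eval$ take time $\tO(r/Q)$ and $\Toggle$ takes amortized time $\tO(r/\sqrt Q)$. With high probability it is correct throughout the phase.
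\end{lemma}
\begin{proof}
\emph{Hubs.} Note that $r\ge Q$, since layers are nonempty. Sample $\lceil c\,(r/Q)\ln n\rceil$ points of the band independently and uniformly, for a large constant $c$. The upper right corners of their cells are the \emph{hubs}. A hub remains a hub if its point is deleted.

For each hub $h$ we keep two instances of Lemma~\ref{lem:antichains}, both with parameter $\lceil\sqrt Q\rceil$. The \emph{forward} instance has source $h$ and query cut $\beta$. It holds the contents of the cells $p$ of the band with $h\le p^-$. Write $b_h(t')$ for its answer at $\beta(t')\ge h$.

The \emph{backward} instance holds the contents of the cells $p$ of the band with $p\le h$. It is defined through the reflection $(x,y)\mapsto(N-y,N-x)$, with the image of $h$ as source and the image of $\alpha$ as query cut. This reflection preserves diagonals, reverses paths, and maps the quadrant $\NW$ of a cell to the quadrant $\NW$ of its image. So it preserves scores. The instance gives the best score $a_h(t)$ from $\alpha(t)\le h$ to $h$.

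Each instance starts with at most $r$ points and $Q$ layers. It is built in time $\tO(r)$, and a half-update costs $\tO(\sqrt Q+r/Q)=\tO(\sqrt Q)$.

A half point of the band belongs to the forward instance if $h\in\SW$, to the backward instance if $h\in\NE$, and to neither otherwise. Put $e_h=1$ if the band has a half point and $h\in\NW$, and $e_h=0$ otherwise. By~\eqref{eq:concat}, the best score in the band from $\alpha(t)$ through $h$ to $\beta(t')$ is $a_h(t)+b_h(t')+e_h$.

\emph{Operations.} For each hub we store $a_h$ and $f+a_h$ on the interval $\{t:\alpha(t)\le h\}$, in search trees with prefix addition and maximum. Initially $f$ is constant, and $a_h$ has steps only where $\alpha$ crosses the row or column of a point of the band. So these trees are built with $O(r)$ queries per hub.

The operation $\Shift$ is applied to the tree of $f+a_h$ for every hub. The operation $\Toggle$ is passed to the instances that contain the cell. By Lemma~\ref{lem:monotone} in the backward instance, each $a_h$ then changes on a prefix. We find this prefix by binary search and update both trees. Finally, $\Eval(t')$ returns
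\[
\max_{h\le\beta(t')}\Bigl(\max_t\bigl(f(t)+a_h(t)\bigr)+b_h(t')+e_h\Bigr).
\]
There are $\tO(r/Q)$ hubs, so the time bounds follow.

\emph{Correctness.} Let $f=F_\alpha$. The returned value is at most $F_\beta(t')$, with equality if some path that attains $F_\beta(t')$ passes through a hub. Fix one such optimal path $\pi$ for every moment of the phase and every $t'$, independently of the sample.

Suppose that $u_1$ insertions and $u_2$ deletions have been started, so that $u_1+u_2\le T$. Initially $F_\beta(t')=i+Q$, and hence $\pi$ now has score at least $i+Q-u_2$. Before reaching $\alpha$ it collects at most $i$ old points. New points and the bonus contribute at most $u_1+1$. So $\pi$ collects at least $Q-T-1\ge Q/2$ old points of the band. The sample misses all of them with probability at most $(1-Q/(2r))^{c(r/Q)\ln n}\le n^{-c/2}$. A union bound over the $O(TN)=n^{O(1)}$ paths completes the proof.
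\end{proof}

\subsection{Combining the Two Parts}

\begin{theorem}[Main Theorem]\label{thm:main}
After $\tO(n^{10/9})$ preprocessing, the exact length of an LIS can be maintained under insertions and deletions in amortized time $\tO(n^{4/9})$ per update. Each answer is correct with probability at least $1-n^{-C}$, for any desired constant $C$. This holds even if the updates depend on earlier answers.
\end{theorem}
\begin{proof}
Let $w$ be the least integer $w\ge2$ such that $w^9$ is at least the number of points at the start of the phase. Put
\[
q=w^4,\qquad Q=w^6,\qquad T=\lfloor Q/4\rfloor,\qquad s=\bot .
\]
The cuts $\lambda_0,\lambda_Q,\lambda_{2Q},\dots$ and $\partial_\top$ divide the points into \emph{pieces}. A piece is \emph{thin} if it is not the last one and has at most $wQ$ points. The other pieces are \emph{fat}.

We build one cascade. A thin piece is a single stage, given by Lemma~\ref{lem:chains}; its hypothesis holds because $wQ\le Q^{3/2}$. A fat piece is divided into groups of $q$ layers, which is possible since $q$ divides $Q$. These groups are subdivided, given explicit stages, and split during the phase exactly as in the proof of Lemma~\ref{lem:antichains}. That argument needs only $T\le q^2$ and the stored functions on the two cuts of the band being split.

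There are at most $w^9/(wQ)+1=w^2+1$ fat pieces, each with at most $Q/q=w^2$ groups. Subdividing adds at most $w^9/q^2=w$ stages, and splitting adds at most $T/q\le w^2$. So there are $O(w^4)$ explicit stages. The costs per half-update are as follows.
\begin{itemize}\itemsep0pt
\item Passing the change through all explicit stages takes time $\tO(w^4)$.
\item Passing it through all thin pieces takes time $\tO(w^9/Q)=\tO(w^3)$.
\item A $\Toggle$ in an explicit stage takes amortized time $\tO(q)=\tO(w^4)$, including splits.
\item A $\Toggle$ in a thin piece takes amortized time $\tO(wQ/\sqrt Q)=\tO(w^4)$.
\end{itemize}
Building the explicit stages takes time $\tO(w^9)$. A thin piece with $r$ points takes time $\tO(r^2/Q)=\tO(wr)$. So a phase starts with $\tO(w^{10})$ work, which is $\tO(w^4)$ per update. Since $w=O(n^{1/9})$, the time bounds follow.

For a fixed update sequence, a union bound over the thin pieces shows that with high probability all stages are correct throughout the phase. Then so is Algorithm~\ref{alg:cascade}. Now suppose that updates depend on earlier answers, and fix the history before the phase and the adversary's random bits. Consider the update sequence that the adversary would produce if all answers in the phase were correct. It is independent of our samples. With high probability we answer it correctly, and then it is the sequence that actually occurs.

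A failed sample cannot affect later phases, since each phase is rebuilt from the current points. If a failure makes a phase exceed its time budget, we answer arbitrarily until that phase ends.
\end{proof}

\section{Proofs Deferred from Section~\ref{sec:band}}\label{sec:missing}

\begin{proof}[Proof of Lemma~\ref{lem:envelope}]
Recursively halve the interval of rows until no interval has a mark in its interior. This gives a tree of depth $O(\log N)$ with $\tO(c+1)$ nodes. Each node stores an offset, and $f(t)$ is the sum of the offsets above $t$. For a node $J$, let $E_J(t')=\max_{t\in J}(f(t)+M[t,t'])$. At a leaf this is computable in time $\tO(1)$ by assumption.

Let $J$ have children $J_1<J_2$, and let $d$ be the last row of $J_1$. We assign every column $t'$ to a child that attains $E_J(t')$. If $hi(t')\le d$ we choose $J_1$, and if $lo(t')>d$ we choose $J_2$. These columns form a prefix and a suffix, respectively. For the columns in between, both values are finite, and we choose $J_2$ exactly when $E_{J_2}(t')>E_{J_1}(t')$.

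The columns assigned to $J_2$ form a suffix. To see this, let $t'<t''$ be two of the columns in between, and let $t'$ be assigned to $J_2$. Let $u\in J_2$ attain $E_{J_2}(t')$, and let $v\in J_1$ attain $E_{J_1}(t'')$. The Monge property gives
\[
f(u)+M[u,t'']-f(v)-M[v,t'']\ \ge\ f(u)+M[u,t']-f(v)-M[v,t']\ >\ 0 .
\]
So $t''$ is assigned to $J_2$ as well.

Each internal node stores the start of this suffix as its \emph{threshold}. A value $E_J(t')$ is computed by one descent, which proves (a). A threshold is computed in time $\tO(1)$ by binary search once the thresholds below it are known. This gives the construction time.

A threshold stays valid if the same vector is added to all rows of its node. For (b), we refine the tree along one path, change $O(\log N)$ offsets, and recompute the thresholds on that path bottom-up. For (c), we mark the steps of $\theta$ and recompute, bottom-up, the thresholds of the $\tO(c')$ nodes that have such a step in their interior. Copying the nodes that are modified preserves the earlier versions.
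\end{proof}

For a permutation $\pi$ of $\{1,\dots,m\}$, put $\pi^\Sigma[i,j]=|\{a:a>i,\ \pi(a)\le j\}|$ for $0\le i,j\le m$. We use the following result.

\begin{theorem}[Tiskin~\cite{Tis}]\label{thm:tiskin}
The $(\min,+)$ product of $\pi_1^\Sigma$ and $\pi_2^\Sigma$ equals $\pi_3^\Sigma$ for a permutation $\pi_3$, which can be computed from $\pi_1$ and $\pi_2$ in time $O(m\log m)$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:static}]
Consider a node with $\rho\ge1$ points, and delete all rows and columns that contain none of them. A cut becomes a lattice path from $(0,\rho)$ to $(\rho,0)$, namely the boundary of the remaining cells below it. This path is computed in time $\tO(\rho)$. We number its vertices $0,\dots,2\rho$. A vertex of the original cut maps to a vertex of the path by taking ranks, and nested cuts remain nested.

Let $\gamma\le\delta$ be two such paths. For the $i$th vertex $(x,y)$ of $\gamma$ and the $j$th vertex $(x',y')$ of $\delta$, let $L$ be the size of a longest chain between them, with $L=0$ if $(x,y)\not\le(x',y')$. Define
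\[
E_{\gamma\delta}[i,j]=\max(x'-x,0)+\max(y-y',0)-L .
\]
Access to this matrix gives access to the band matrix. We have $E_{\gamma\gamma}[i,j]=\max(j-i,0)$, which is the matrix of the identity permutation.

Move $\delta$ across one cell, so that its $j$th vertex goes from $(x'-1,y'-1)$ to $(x',y')$. If the cell is a point, the matrix is unchanged. Otherwise only column $j$ changes, and its entries become
\[
\min\bigl(E_{\gamma\delta}[i,j-1]+1,\ E_{\gamma\delta}[i,j+1]\bigr).
\]
When $x'>x$ and $y'>y$, this is the usual recurrence for longest chains. When exactly one of these inequalities holds, all values of $L$ involved are zero and the claim is immediate. At least one holds, since the cell is above $\gamma$.

The second operation is $(\min,+)$ multiplication by the matrix of the transposition $(j\ \,j+1)$. Indeed, that matrix differs from the identity's only in the entry $[j,j]$, which is $1$. Thus $E_{\gamma\delta}$ is a product of such matrices, one for each empty cell between $\gamma$ and $\delta$. By Theorem~\ref{thm:tiskin} it has the form $\pi^\Sigma$. By associativity, $E_{\gamma\delta}$ is the product of $E_{\gamma\mu}$ and $E_{\mu\delta}$ whenever $\gamma\le\mu\le\delta$.

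We now proceed bottom-up; leaves and empty nodes are trivial. At an internal node, the children's structures give any entry of the two factors in the node's own coordinates, in time $\tO(1)$. We recover their permutations by one binary search per row, and multiply them by Theorem~\ref{thm:tiskin}. The result is stored in a range tree for dominance counting. This takes time $\tO(\rho)$, and each point belongs to $O(\log N)$ nodes.
\end{proof}

\section{Faster Updates for a Short LIS}

When the LIS is short, the antichain part alone suffices, and no randomness is needed. The following bound improves on the $\tO(k)$ of~\cite{CCP} whenever $k$ is polynomially larger than $n^{1/3}$.

\begin{corollary}
If the length of the LIS never exceeds a given bound $k\le n$, it can be maintained deterministically in amortized time $\tO(\sqrt k+n^{1/3})$ per update.
\end{corollary}
\begin{proof}
Use Lemma~\ref{lem:antichains} with $s=\bot$, $\gamma^*=\partial_\top$ and $q=\lceil\sqrt k+n^{1/3}\rceil$. Rebuild after every $\min(q^2,n)$ updates.
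\end{proof}

\section{Conclusions and Open Problems}

Exact dynamic LIS can be solved polynomially faster than $\sqrt n$ per update. Our algorithm only uses the two orders on the elements. Hence the same bound holds for the length of a longest common subsequence of two strings without repeated letters, under insertions and deletions in either string.

The bound is amortized and the algorithm is Monte Carlo; we have not removed either restriction. We also do not claim that $4/9$ is the right exponent. The $n^{1/3-\varepsilon}$ conditional lower bound of~\cite{GJ2} needs queries on subarrays, and we know of no polynomial lower bound for the problem studied here. Sharing work among the hubs of a piece seems the most direct way to a smaller exponent.

\end{document}
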